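\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\z}{\bar z}
\newcommand{\uz}{\underline{z}}
\newcommand{\h}{\bar h}
\newcommand{\bJ}{\bar J}
\newcommand{\bG}{\bar G}
\newcommand{\bL}{\bar L}
\newcommand{\bN}{\bar N}
\newcommand{\e}{\mathbf{e}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cG}{\mathcal{G}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{center}
{\LARGE\bf Central charges of unitary $N=(2,2)$ full vertex algebras and Arnold's exceptional singularities}
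\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{6mm}
\begin{center}\textbf{\large Abstract}\end{center}

We prove that no compact, unitary, modular invariant $N=(2,2)$ superconformal field theory has central charge in the interval $(3,22/7)$. The theories are formulated as full vertex operator superalgebras, in which the difference of the two $U(1)$-charges is integral. They are not assumed to be rational or to have a Landau--Ginzburg description. The product of the minimal models of levels $1$ and $5$ attains the bound, and every theory with $c=22/7$ has the Hodge numbers of the singularity $E_{12}$. More generally, the only possible central charges in $(3,36/11)$ are $22/7$, $16/5$ and $13/4$, the first three values in Arnold's list of exceptional singularities. The central charges in $(3,7/2)$ are rational numbers and can accumulate only at $7/2$. The proof uses spectral flow in the operator product expansion, together with the Witten indices of the flowed sectors.

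\vspace{5mm}
\tableofcontents

\begin{center}\textbf{\large Introduction}\end{center}
\vspace{2mm}

A unitary $N=2$ superconformal field theory (SCFT) with $c<3$ has central charge $3k/(k+2)$ for an integer $k$ \cite{BFK}. These theories are governed by the simple singularities \cite{VW,CV,Gray}. For $c\ge3$, representation theory allows every real value of $c$. Which of these values belong to a compact SCFT is a basic question in the classification of $N=2$ theories.

Singularity theory suggests an answer. After the simple singularities, and the simple elliptic ones at $c=3$, Arnold's classification \cite{Ar} continues with the exceptional unimodal singularities. Their Landau--Ginzburg models have central charges
\[
\frac{22}{7},\quad \frac{16}{5},\quad \frac{13}{4},\quad \frac{36}{11},\quad\dots.
\]
Not every SCFT is a Landau--Ginzburg model, so this list does not by itself exclude any value. The corresponding question without supersymmetry is whether there is a ``desert'' above $c=1$, where the smallest known central charge is $8/7$; see \cite{KPV,Na,BLLT} for the conjecture and for recent constraints. The purpose of this paper is to settle the $N=(2,2)$ version of this question, with the optimal constant.

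We work with the unitary $N=(2,2)$ full vertex operator superalgebras (full VOAs) of Moriwaki \cite{Mor}. Their definition includes a discrete spectrum, a unique vacuum and, following \cite{LVW}, the integrality of $J(0)-\bJ(0)$. We add modular invariance of the partition function with chemical potentials. For such a theory of central charge $(c,c)$ we prove
\[
3<c<\frac{36}{11}\quad\Longrightarrow\quad c\in\Bigl\{\frac{22}{7},\ \frac{16}{5},\ \frac{13}{4}\Bigr\}.
\]
If $c=22/7$, the cohomology ring has the same graded dimension as the Jacobi ring of $x^3+y^7$. Moreover, for every $c_0<7/2$ only finitely many central charges occur in $(3,c_0]$, and all of them are rational. The precise statement is Theorem \ref{thm_main}.

The idea we take from \cite{Mor} is to split off the $U(1)$-currents. What remains is a generalized full vertex algebra $\Om$, and spectral flow changes only the Heisenberg factor. Spectral flow therefore acts on operator products as well as on representations. In \cite{Mor} this is applied to a class of top degree, whose weight in $\Om$ is zero, and it yields Poincar\'e duality. We apply it to classes whose weight in $\Om$ is small.

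Write $c=3+6\ep$. An odd cohomology class has scaling dimension at least $1/2$, but its dimension in $\Om$ is at most $\ep$. Crossing symmetry forces its square to contain a vector of small dimension in $\Om$. Locality allows this only when the class has charges $(\ep,1+\ep)$ or $(1+\ep,\ep)$. Thus the odd classes, which could otherwise cancel the even ones in an index, are confined to two bidegrees.

The second ingredient is the family of Witten indices of the flowed sectors. By modular invariance they are determined by one finitely supported sequence of integers $\nu_k$. By unitarity they have definite signs, apart from a margin of width $\ep$. Comparing Galois conjugate charges then leads to inequalities such as
\[
\ep\ \ge\ \frac16-\frac17=\frac1{42},
\]
which is the origin of the number $22/7$. One infinite family of sequences satisfies all the sign conditions. We exclude it by the charge sum rule, and here the control of the odd classes is needed.

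To our knowledge, no interval above $3$ was previously excluded for general $N=(2,2)$ SCFTs. The closest earlier results are the following. Landau--Ginzburg models with $c<6$ are classified in \cite{DM}. Cecotti and Vafa \cite{CV} obtain arithmetic restrictions on the charges of theories that have a massive deformation. Benjamin, Ooguri, Shao and Wang \cite{BOSW} show that $c$ is rational if the holomorphic $R$-symmetry is assumed to be compact. Lin, Shao, Wang and Yin \cite{LSWY} bound gaps in operator products of chiral primaries for $3\le c\le 9$.

Several of our tools are known. The sum rule is due to Aharony, Yankielowicz and Schellekens \cite{AYS}. The modular properties of the elliptic genus and of twisted indices go back to \cite{KYY,Va}. Our sign rule is modeled on the Galois parity rule for modular invariants of rational theories \cite{CG}. The selection rules in Section \ref{sec_odd} are of the type found in \cite{LSWY}, and differentiating the crossing equation at its symmetric point is the method of \cite{RRTV}.

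\vspace{2mm}
Section 1 recalls full VOAs and spectral flow and states the main theorem. Section 2 treats odd cohomology classes and does not use modular invariance. Section 3 introduces the twisted Witten indices and proves the sign rule. Section 4 proves the main theorem and compares it with singularity theory.

\vspace{3mm}
\begin{center}\textbf{\large Notations}\end{center}
\begin{itemize}
\item[] $\e(x)=\exp(2\pi ix)$, and $\|x\|$ is the distance from $x$ to $\Z$.
\item[] $\ord(u)$: the order of $u$ in $\R/\Z$.
\item[] $d,\ep$: the numbers defined by $c=3d$ and $d=1+2\ep$.
\item[] $N_a,\bN_a$: the Hamiltonians of the flowed sectors, \S\ref{sec_full}.
\item[] $h_{p,q}$: the Hodge numbers, \S\ref{sec_full}.
\item[] $\Om$, $Y_\Om$: the coset of the $U(1)$-currents and its vertex operator, \S\ref{sec_flow}.
\item[] $m(x)$, $M(u)$: signed numbers of cohomology classes, \S\ref{sec_genus}.
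\item[] $S_a(u)$, $\nu_k$: the twisted indices and their multiplicities, \S\ref{sec_index}.
\item[] $U_k$: the characteristic function of $\frac1k\Z/\Z\subset\R/\Z$.
\end{itemize}

\section{Preliminary}

Section \ref{sec_full} lists the properties of unitary $N=(2,2)$ full VOAs that we use. Section \ref{sec_flow} recalls the coset $\Om$ and spectral flow. Section \ref{sec_main} defines modular invariance and states the main theorem.

\subsection{Unitary $N=(2,2)$ full VOA}\label{sec_full}
Throughout, $F$ is a unitary $N=(2,2)$ full VOA of central charge $(3d,3d)$ in the sense of \cite[\S1.3, \S1.4]{Mor}. It has the following properties.

\begin{enumerate}
\item[(F1)] $F$ carries a positive-definite Hermitian form. It is the orthogonal sum of the joint eigenspaces $F^{p,q}_{h,\h}$ of $L(0),\bL(0),J(0),\bJ(0)$, with eigenvalues $h,\h,p,q$. The part with $h+\h$ below any bound is finite-dimensional, and $F_{0,0}=\C\vac$. If $F^{p,q}_{h,\h}\ne0$, then $p-q\in\Z$ and $h-\h\in\frac{p-q}2+\Z$, and the parity $(-1)^F$ equals $(-1)^{p-q}$.

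\item[(F2)] Two supercommuting $N=2$ Neveu--Schwarz algebras act on $F$. We have $[J(m),J(n)]=dm\,\delta_{m+n,0}$, $[J(0),G_r^\pm]=\pm G^\pm_r$, $(G_r^\pm)^2=0$ and
\[
[G^+_r,G^-_s]_+=L(r+s)+\tfrac{r-s}2J(r+s)+\tfrac d2\bigl(r^2-\tfrac14\bigr)\delta_{r+s,0}.
\]
The adjoints of $L(n),J(n),G^+_r$ are $L(-n),J(-n),G^-_{-r}$. The same holds for the barred operators.

\item[(F3)] Only monomials $z^\la\z^{\la'}$ with $\la-\la'\in\Z$ occur in $Y(v,\uz)w$. Modes of holomorphic and anti-holomorphic fields obey the usual commutator formula, and
\[
Y(v,\uz)w=(-1)^{|v||w|}e^{zL(-1)+\z\bL(-1)}Y(w,-\uz)v.
\]

\item[(F4)] The matrix elements of
\[
Y(v,\uz_1)Y(w,\uz_2),\qquad (-1)^{|v||w|}Y(w,\uz_2)Y(v,\uz_1),\qquad Y(Y(v,\uz_1-\uz_2)w,\uz_2)
\]
converge absolutely for $|z_1|>|z_2|$, $|z_2|>|z_1|$ and $|z_2|>|z_1-z_2|$, respectively. They are restrictions of one real analytic function on $\{z_1z_2(z_1-z_2)\neq0\}$.

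\item[(F5)] There is an anti-linear involution $v\mapsto v^*$ which commutes with $L(n),\bL(n)$ and anticommutes with $J(n),\bJ(n)$. If $v$ is homogeneous and quasi-primary, that is, $L(1)v=\bL(1)v=0$, then $\langle u,Y(v,1)w\rangle=\pm\langle Y(v^*,1)u,w\rangle$, with a sign depending only on $v$.
\end{enumerate}

For $a\in\Z$, set
\[
N_a=[G^+_{a-1/2},G^-_{1/2-a}]_+=L(0)+\bigl(a-\tfrac12\bigr)J(0)+\tfrac d2a(a-1),
\]
and define $\bN_a$ in the same way. By (F2), $N_a$ is non-negative and commutes with $G^+_{a-1/2}$ and $G^-_{1/2-a}$. Also $N_{a+1}-N_a=J(0)+da$.

\begin{lem}\label{lem_N}
Let $0\ne w\in F^{p,q}_{h,\h}$ and $N_aw=\la w$.
\begin{enumerate}
\item If $\la=0$, then $G^+_{a-1/2}w=G^-_{1/2-a}w=0$ and $0\le p+da\le d$.
\item If $\la>0$ and $G^+_{a-1/2}w=0$, then $\la\ge1-p-da$.
\item If $\la>0$ and $G^-_{1/2-a}w=0$, then $\la\ge1+p+d(a-1)$.
\end{enumerate}
The same statements hold for $\bN_a$, with $q$ in place of $p$.
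\end{lem}
\begin{proof}
The two odd operators are adjoint to each other, so they vanish on $\ker N_a$. The bounds in (1) express $N_{a\pm1}\ge0$. In (2), the vector $G^-_{1/2-a}w$ is non-zero and has charge $p-1$, and $N_{a+1}$ acts on it by $\la+p-1+da$. In (3), the vector $G^+_{a-1/2}w$ is non-zero, and $N_{a-1}$ acts on it by $\la-p-1-d(a-1)$.
\end{proof}

A vector of $F^{p,q}_{p/2,q/2}\subset\ker N_0\cap\ker\bN_0$ is called a \textbf{c-c primary} vector of charge $(p,q)$. These vectors represent the cohomology $H^{p,q}(F,d_B)$ of the $B$-twist \cite[\S2.2]{Mor}. The \textbf{Hodge numbers} are $h_{p,q}=\dim F^{p,q}_{p/2,q/2}$, and they vanish unless $0\le p,q\le d$. By Lemma \ref{lem_N} and $N_0\ge0$, a c-c primary vector is annihilated by $G^+_{-1/2}$, by $G^-_r$ for $r\ge\frac12$, and by $L(n),J(n)$ for $n\ge1$. The same holds for the barred operators.

\subsection{The coset $\Om$ and spectral flow}\label{sec_flow}
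Let $\Om^{p,q}$ be the space of vectors of charge $(p,q)$ annihilated by all $J(n),\bJ(n)$ with $n\ge1$, and set $\Om=\bigoplus\Om^{p,q}$. Then
\[
F=\bigoplus_{p,q}\Om^{p,q}\otimes\mathcal F(p,q),
\]
where $\mathcal F(p,q)$ is the Fock module of charge $(p,q)$. Subtracting the Sugawara operators of $J,\bJ$ from $L(n),\bL(n)$ gives unitary Virasoro actions $L_\Om(n),\bL_\Om(n)$ on $\Om$. A vector in $\Om^{p,q}\cap F_{h,\h}$ has \textbf{coset weights} $(h-\frac{p^2}{2d},\,\h-\frac{q^2}{2d})$, which are non-negative. We call their sum its \textbf{coset dimension}.

We use the following result of \cite[Theorem 5.3]{M1}; see \cite[\S3.1]{Mor} for the super case and \cite{Li} for the chiral case. The space $\Om$ is a generalized full vertex operator superalgebra, graded by charge and coset weights, with Virasoro operators $L_\Om(n),\bL_\Om(n)$. Its vertex operator $Y_\Om$ is determined by
\begin{equation}\label{eq_factor}
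Y(v,\uz)w=z^{pp'/d}\,\z^{qq'/d}\,E_{p,q}(\uz)\,Y_\Om(v,\uz)w\qquad(v\in\Om^{p,q},\ w\in\Om^{p',q'}),
\end{equation}
where
\[
E_{p,q}(\uz)=\exp\Bigl(\sum_{n\ge1}\frac{pJ(-n)z^n+q\bJ(-n)\z^n}{dn}\Bigr).
\]
In particular, if $v\in\Om$ is quasi-primary with left coset weight $t$, then
\begin{equation}\label{eq_L1}
[L_\Om(1),Y_\Om(v,\uz)]=(z^2\partial_z+2tz)Y_\Om(v,\uz),
\end{equation}
and similarly for $\bL_\Om(1)$. For $\xi,\xi'\in\Om$ and $0<x<1$, the Heisenberg relations give
\begin{equation}\label{eq_E}
\langle E_{p',q'}(1)\xi',E_{p,q}(x)\xi\rangle=(1-x)^{-(pp'+qq')/d}\langle\xi',\xi\rangle.
\end{equation}

The spectral flow of \cite[\S3.3]{Mor} is $F(\la,\mu)=\bigoplus\Om^{p,q}\otimes\mathcal F(p-\la d,q-\mu d)$. Identify it with $F$ as a vector space. Then $N_a$ is the operator $L(0)-\frac c{24}$ on $F(\frac12-a,\mu)$, so that
\[
R_a=\ker N_a\cap\ker\bN_0
\]
is the space of ground states of $F(\frac12-a,\frac12)$. It is finite-dimensional by Lemma \ref{lem_N} (1) and (F1).

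\subsection{Modular invariance and the main theorem}\label{sec_main}
The following is the standard transformation law in the Neveu--Schwarz sector; compare \cite[(2.5)]{BOSW}.

\begin{dfn}\label{def_mod}
We call $F$ \textbf{modular invariant} if
\[
Z(\tau,z,w)=\tr_F\,\e\bigl(\tau(L(0)-\tfrac d8)-\bar\tau(\bL(0)-\tfrac d8)+zJ(0)-w\bJ(0)\bigr)
\]
converges absolutely for $\mathrm{Im}\,\tau>0$ and $z,w\in\C$, and
\begin{equation}\label{eq_S}
Z\Bigl(-\frac1\tau,\frac z\tau,\frac w{\bar\tau}\Bigr)=\e\Bigl(\frac{dz^2}{2\tau}-\frac{dw^2}{2\bar\tau}\Bigr)Z(\tau,z,w).
\end{equation}
\end{dfn}

We will prove the following theorem in Section \ref{sec_proof}.

\begin{thm}\label{thm_main}
Let $F$ be a modular invariant unitary $N=(2,2)$ full VOA of central charge $(c,c)$ with $c>3$.
\begin{enumerate}
\item If $c<\frac{36}{11}$, then $c\in\{\frac{22}7,\frac{16}5,\frac{13}4\}$. In particular, $c\ge\frac{22}7$ always holds.
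\item If $c=\frac{22}7$, then $h_{p,q}=0$ for $p\ne q$, and
\[
\sum_ph_{p,p}\,t^p=(1+t^{1/3})(1+t^{1/7}+t^{2/7}+\dots+t^{5/7}).
\]
\item If $c\le\frac72$, then $c\in\Q$. For each $c_0<\frac72$ there is a finite set, independent of $F$, which contains $c$ whenever $c\le c_0$.
\end{enumerate}
\end{thm}

\section{Squares in the coset and odd cohomology classes}

In Section \ref{sec_square} we show that the square of a vector of small coset dimension contains a vector of small coset dimension. In Section \ref{sec_odd} we apply this to c-c primary vectors.

\subsection{Square of a light vector}\label{sec_square}
For homogeneous quasi-primary vectors $v_1,\dots,v_4$ and $0<x<1$, set
\[
\cG(v_1,v_2,v_3,v_4;x)=\langle v_1,Y(v_2,1)Y(v_3,x)v_4\rangle.
\]

\begin{lem}\label{lem_cross}
We have $\cG(v_1,v_2,v_3,v_4;x)=\pm\cG(v_1,v_4,v_3,v_2;1-x)$, with a sign independent of $x$.
\end{lem}
\begin{proof}
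Let $\cG_{ijk}(z_1,z_2)$ be the real analytic function attached by (F4) to $\langle v_1,Y(v_i,\uz_1)Y(v_j,\uz_2)v_k\rangle$. For $|z_2|>|z_1-z_2|$ it equals $\langle v_1,Y(Y(v_i,\uz_1-\uz_2)v_j,\uz_2)v_k\rangle$. Apply the skew-symmetry in (F3) to the outer vertex operator. Since $v_1$ is orthogonal to the images of $L(-1)$ and $\bL(-1)$, we obtain
\[
\cG_{ijk}(z_1,z_2)=\pm\cG_{kij}(-z_2,z_1-z_2).
\]
By analyticity this holds on the whole domain. Moreover $\cG_{ijk}(z_1,z_2)=\pm\cG_{jik}(z_2,z_1)$ by (F4), and $\cG_{ijk}(-z_1,-z_2)=\pm\cG_{ijk}(z_1,z_2)$ by homogeneity. Hence
\[
\cG_{234}(1,x)=\pm\cG_{423}(-x,1-x)=\pm\cG_{342}(x-1,-1)=\pm\cG_{432}(1,1-x).\qedhere
\]
\end{proof}

By a \textbf{leading coefficient} of $Y(v,\uz)v$ we mean a non-zero coefficient of a monomial $z^\la\z^{\la'}$ with $\la+\la'$ minimal. If $v\in\Om^{p,q}$ is homogeneous, then by \eqref{eq_factor} these are exactly the non-zero coefficients of $Y_\Om(v,\uz)v$ of least coset dimension.

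\begin{prop}\label{prop_square}
Let $0\ne v\in\Om^{p,q}$ be homogeneous and quasi-primary, of coset dimension $\delta\le\frac1{12}$. Then $Y(v,\uz)v\ne0$, and its leading coefficients have coset dimension at most $\frac7{12}$.
\end{prop}
\begin{proof}
Consider
\[
\xi=Y_\Om(v,1)v,\qquad\eta=Y_\Om(v,1)v^*,\qquad\eta'=Y_\Om(v^*,1)v
\]
as formal sums of their components of coset weights $(t,\bar t)$. Set
\[
f(x)=\sum\|\xi_{t,\bar t}\|^2x^{t+\bar t},\qquad g(x)=\sum\|\eta_{t,\bar t}\|^2x^{t+\bar t},\qquad\tilde g(x)=\sum\langle\eta'_{t,\bar t},\eta_{t,\bar t}\rangle x^{t+\bar t}.
\]
With $\kappa=(p^2+q^2)/d$, the formulas (F5), \eqref{eq_factor} and \eqref{eq_E} give the identities of series
\begin{equation}\label{eq_three}
\begin{aligned}
\cG(v,v^*,v,v;x)&=\pm x^{\kappa-2\delta}(1-x)^{-\kappa}f(x),\\
\cG(v^*,v^*,v,v^*;x)&=\pm x^{-\kappa-2\delta}(1-x)^{-\kappa}g(x),\\
\cG(v,v,v,v^*;x)&=\pm x^{-\kappa-2\delta}(1-x)^{\kappa}\,\tilde g(x).
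\end{aligned}
\end{equation}
The series $f$, $g$ and $(1-x)^{-\kappa}$ have non-negative coefficients, so $f$ and $g$ converge on $(0,1)$ by (F4). Also $g>0$, because $\langle\vac,\eta\rangle=\pm\|v^*\|^2\ne0$.

We next compare $\eta'$ with $\eta$. Both lie in the completion of $\Om^{0,0}$, on which $L_\Om(n)=L(n)$ and $\bL_\Om(n)=\bL(n)$ for $n=0,\pm1$. By unitarity, $\Om^{0,0}$ is an orthogonal sum of irreducible lowest weight modules for these six operators. Let $O$ run over their lowest weight vectors, let $\pi_O$ be the corresponding projections, and let $\ell_O\in\Z$ be the difference of the two weights of $O$. By \eqref{eq_factor} and skew-symmetry,
\[
\langle O,\eta'\rangle=\langle O,Y(v^*,1)v\rangle=\pm\langle O,Y(v,-1)v^*\rangle=\sigma(-1)^{\ell_O}\langle O,\eta\rangle,
\]
where $\sigma=\pm1$ does not depend on $O$. By \eqref{eq_L1},
\[
L(1)\eta_{t+1,\bar t}=t\,\eta_{t,\bar t},\qquad\bL(1)\eta_{t,\bar t+1}=\bar t\,\eta_{t,\bar t},
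\]
and $\eta'$ satisfies the same relations. So does $\pi_O\eta'-\sigma(-1)^{\ell_O}\pi_O\eta$, whose component along $O$ is zero. A non-zero component of least dimension in this difference would be a second lowest weight vector of an irreducible module. Therefore $\pi_O\eta'=\sigma(-1)^{\ell_O}\pi_O\eta$, and
\[
\tilde g=\sigma(g-2g_1),
\]
where $g_1$ is the contribution to $g$ of the modules with $\ell_O$ odd. In particular $\tilde g$ converges absolutely on $(0,1)$. All exponents in $g_1$ are at least $1$, since weights are non-negative and $|\ell_O|\ge1$.

Lemma \ref{lem_cross} and \eqref{eq_three} now give
\begin{align}
x^{-2\delta}g(x)&=(1-x)^{-2\delta}g(1-x),\label{eq_c1}\\
x^{-2\delta}f(x)&=\pm(1-x)^{-2\delta}(g-2g_1)(1-x).\label{eq_c2}
\end{align}
From here on we evaluate all functions at $x=\frac12$ and write a dot for $x\frac d{dx}$. By \eqref{eq_c1}, $\dot g=2\delta g$. Hence $g_1\le\dot g_1\le\dot g=2\delta g$, and so $g-2g_1\ge(1-4\delta)g>0$. The sign in \eqref{eq_c2} is therefore positive, and
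\[
f=g-2g_1\ge(1-4\delta)g>0.
\]
Differentiating \eqref{eq_c2}, we obtain
\[
\dot f=4\delta f-(\dot g-2\dot g_1)\le4\delta f+2\delta g\le\Bigl(4\delta+\frac{2\delta}{1-4\delta}\Bigr)f\le\frac7{12}f.
\]
Since $f$ is a non-zero series with non-negative coefficients, its least exponent is at most $\frac7{12}$.
\end{proof}

\subsection{Odd cohomology classes}\label{sec_odd}

\begin{thm}\label{thm_odd}
Assume $0<\ep\le\frac1{12}$.
\begin{enumerate}
\item If $p\ne q$ and $h_{p,q}\ne0$, then $(p,q)=(\ep,1+\ep)$ or $(1+\ep,\ep)$.
\item If $p\le\frac1{12}$ and $h_{p,p}\ne0$, then $h_{2p,2p}\ne0$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) We have $|p-q|\le d<2$, so $|p-q|=1$. The argument is symmetric in the two chiralities. We may therefore take a non-zero c-c primary vector $v$ of charge $(t,1+t)$ with $0\le t\le2\ep$. Put $t'=2\ep-t$. Then $v\in\Om$ is quasi-primary, and its coset dimension is
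\[
\frac{t(d-t)}{2d}+\frac{(1+t)t'}{2d}\le\frac{t+t'}2=\ep.
\]
By Proposition \ref{prop_square}, $Y(v,\uz)v$ has a leading coefficient $w$, say at $z^\la\z^{\la'}$, of coset dimension at most $\frac7{12}$. The vector $w$ has weights $(t+\la,1+t+\la')$ and charge $(2t,2+2t)$. Thus
\[
N_0w=\la w,\qquad\bN_{-1}w=\bar\la w,\qquad\text{where }\bar\la=\la'-1-2t+2\ep.
\]
In terms of these eigenvalues, the coset dimension of $w$ is
\[
\la+\bar\la+t\Bigl(1-\frac{2t}d\Bigr)+t'\Bigl(1-\frac{2t'}d\Bigr)\ge\la+\bar\la.
\]
Hence $\la+\bar\la\le\frac7{12}$.

Since $G^+_{-1/2}$ is a derivation which annihilates $v$, we have $G^+_{-1/2}w=0$. Since $\bG^-_rv=0$ for $r\ge\frac12$, the commutator formula gives $[\bG^-_r,Y(v,\uz)]_+=\z^{\,r+1/2}\,Y(\bG^-_{-1/2}v,\uz)$. Therefore
\[
(\bG^-_{3/2}-\z\,\bG^-_{1/2})Y(v,\uz)v=0,
\]
and $\bG^-_{3/2}w=0$ because $w$ is leading.

By Lemma \ref{lem_N} (2) with $a=0$, either $\la=0$ or $\la\ge1-2t$. By Lemma \ref{lem_N} (3) with $a=-1$, either $\bar\la=0$ or $\bar\la\ge3+2t-2d=1-2t'$. Both lower bounds are at least $1-4\ep\ge\frac23>\frac7{12}$. Hence $\la=\bar\la=0$, that is, $\la=0$ and $\la'=1+2(t-\ep)$. Finally $\la-\la'\in\Z$ by (F3), and $|2(t-\ep)|<1$. So $t=\ep$.

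(2) A non-zero c-c primary vector $v$ of charge $(p,p)$ has coset dimension $p-p^2/d\le\frac1{12}$. Let $w$ be a leading coefficient of $Y(v,\uz)v$, at $z^\la\z^{\la'}$. Then $N_0w=\la w$ and $\bN_0w=\la'w$, and the coset dimension of $w$ is $\la+\la'+2p(1-2p/d)$. Thus $\la+\la'\le\frac7{12}$. Both $G^+_{-1/2}$ and $\bG^+_{-1/2}$ annihilate $w$, so by Lemma \ref{lem_N} (2) each of $\la,\la'$ is zero or at least $1-2p\ge\frac56$. Hence both are zero, and $w$ is a non-zero c-c primary vector of charge $(2p,2p)$.
\end{proof}

\section{Witten indices of the flowed sectors}

From now on $F$ is modular invariant. Section \ref{sec_genus} recalls the elliptic genus. Section \ref{sec_index} expresses the indices of all the spaces $R_a$ through one sequence of integers and derives the sum rule. Section \ref{sec_sign} determines the signs of these indices.

\subsection{Elliptic genus and Poincar\'e duality}\label{sec_genus}
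Set
\begin{align*}
Z_R(\tau,z,w)&=\tr_F\,(-1)^F\e\bigl(\tau N_0-\bar\tau\bN_0+z(J(0)-\tfrac d2)-w(\bJ(0)-\tfrac d2)\bigr)\\
&=\e\Bigl(\frac{d(\tau-\bar\tau)}8-\frac{d(z-w)}2\Bigr)Z\Bigl(\tau,z+\frac{1-\tau}2,w+\frac{1-\bar\tau}2\Bigr).
\end{align*}

\begin{lem}\label{lem_ZR}
The function $Z_R$ is invariant under $\tau\mapsto\tau+1$ and under $(z,w)\mapsto(-z,-w)$, and it satisfies \eqref{eq_S}. Moreover $h_{p,q}=h_{d-p,d-q}$.
\end{lem}
\begin{proof}
The eigenvalues of $N_0-\bN_0$ are integers by (F1), which gives the first invariance. By \eqref{eq_S},
\begin{align*}
Z_R\Bigl(-\frac1\tau,\frac z\tau,\frac w{\bar\tau}\Bigr)={}&\e\Bigl(\frac{dz^2}{2\tau}-\frac{dw^2}{2\bar\tau}\Bigr)\e\Bigl(\frac{d(\tau-\bar\tau)}8+\frac{d(z-w)}2\Bigr)\\
&\times Z\Bigl(\tau,z+\frac{1+\tau}2,w+\frac{1+\bar\tau}2\Bigr).
\end{align*}
The function $Z$ is even in $(z,w)$ by (F5), and invariant under $(z,w)\mapsto(z+1,w+1)$ by (F1). So the right-hand side equals $\e(\frac{dz^2}{2\tau}-\frac{dw^2}{2\bar\tau})Z_R(\tau,-z,-w)$. Applying this identity twice shows that $Z_R$ is even, and then \eqref{eq_S} follows for $Z_R$. As $\tau\to i\infty$, $Z_R$ tends to
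\[
\sum(-1)^{p-q}h_{p,q}\,\e\bigl(z(p-\tfrac d2)-w(q-\tfrac d2)\bigr).
\]
The evenness of this sum is the last assertion.
\end{proof}

The \textbf{elliptic genus} is $\varphi(\tau,z)=Z_R(\tau,z,0)$. The odd operator $\bG^+_{-1/2}+\bG^-_{1/2}$ has square $\bN_0$ and commutes with $N_0$ and $J(0)$. So the contributions with $\bN_0>0$ cancel, and
\[
\varphi(\tau,z)=\tr_{\ker\bN_0}(-1)^F\e\bigl(\tau N_0+z(J(0)-\tfrac d2)\bigr)
\]
is holomorphic, with only non-negative integral powers of $\e(\tau)$. For $x\in\R$ and $u\in\R/\Z$, set
\[
m(x)=\sum_q(-1)^{x+\ep-q}\,h_{x+\ep,\,q},\qquad M(u)=\sum_{x\in u+\Z}m(x).
\]
The constant term of $\varphi$ is $\sum_xm(x)\e(z(x-\frac12))$. The function $m$ is supported in $[-\ep,1+\ep]$ and satisfies $m(x)=m(1-x)$. In particular $M$ is even.

\subsection{Twisted indices and the sum rule}\label{sec_index}
To a vector of $R_a$ of charge $(p,q)$ we attach the numbers
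\begin{equation}\label{eq_labels}
x=p+da-\ep,\qquad\bar x=q-\ep,\qquad u=x-a\ep,\qquad\sigma=(-1)^{p-q+a}.
\end{equation}
By Lemma \ref{lem_N} (1), $x$ and $\bar x$ lie in $[-\ep,1+\ep]$. Moreover
\begin{equation}\label{eq_sigma}
p-q+a=(u-a\ep)-\bar x.
\end{equation}
For $u\in\R/\Z$, let $S_a(u)\in\Z$ be the sum of the signs $\sigma$ over those vectors of a homogeneous basis of $R_a$ whose third label is congruent to $u$. Thus $S_0=M$.

\begin{prop}\label{prop_nu}
There are integers $\nu_k$ $(k\ge1)$, almost all zero, such that
\[
M=\sum_k\nu_kU_k,\qquad S_a=\sum_{k\mid a}\nu_kU_k\quad(a\ge1).
\]
\end{prop}
\begin{proof}
For $a,b\in\Z$, set
\[
\varphi_{a,b}(\tau,z)=\e\bigl(\tfrac d2(a^2\tau+2az+ab)\bigr)\varphi(\tau,z+a\tau+b).
\]
By Lemma \ref{lem_ZR},
\begin{equation}\label{eq_ab}
\varphi_{a,b}(\tau+1,z)=\varphi_{a,a+b}(\tau,z),\qquad\varphi_{a,b}\Bigl(-\frac1\tau,\frac z\tau\Bigr)=\e\Bigl(\frac{dz^2}{2\tau}\Bigr)\varphi_{b,-a}(\tau,z).
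\end{equation}
On the other hand,
\[
\varphi_{a,b}(\tau,0)=\tr_{\ker\bN_0}(-1)^F\e\bigl(\tau N_a+b(J(0)+\tfrac d2(a-1))\bigr).
\]
The odd operator $G^+_{a-1/2}+G^-_{1/2-a}$ has square $N_a$ and commutes with $\e(bJ(0))$. So only $R_a$ contributes, and $\varphi_{a,b}(\tau,0)$ does not depend on $\tau$. In the notation \eqref{eq_labels} we have $p+\frac d2(a-1)=u-\frac{a+1}2$. Therefore
\[
W(a,b):=(-1)^{a+b+ab}\varphi_{a,b}(\tau,0)=\sum_{u\in\R/\Z}S_a(u)\e(bu).
\]
The sign $(-1)^{a+b+ab}$ equals $1$ exactly when $a$ and $b$ are both even, so it is invariant under $\mathrm{SL}_2(\Z)$. By \eqref{eq_ab}, $W$ is invariant as well. Hence $W(a,b)=W(0,\gcd(a,b))$.

Define $\nu_k\in\C$ by $W(0,b)=\sum_{k\mid b}k\nu_k$ for $b\ge1$. For $a\ge1$ and $b\in\Z$ we get
\[
\sum_uS_a(u)\e(bu)=\sum_{k\mid a,\ k\mid b}k\nu_k=\sum_u\sum_{k\mid a}\nu_kU_k(u)\e(bu).
\]
Distinct characters of $\Z$ are linearly independent, so the formula for $S_a$ follows. In particular $\nu_k=S_k(1/k)\in\Z$.

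Since $|W(0,b)|\le\dim R_0$ and $k$ has at most $2\sqrt k$ divisors, M\"obius inversion gives $|\nu_k|\le2\dim R_0/\sqrt k$. So almost all $\nu_k$ vanish. Finally, the finite exponential sums attached to $M$ and to $\sum_k\nu_kU_k$ agree for all $b\ge1$, so these two functions are equal.
\end{proof}

Let $B_2(x)=x^2-x+\frac16$. The following sum rule is due to \cite{AYS}; we include the short proof.

\begin{prop}\label{prop_sum}
We have $\sum_xm(x)\bigl(\ep-6B_2(x)\bigr)=0$.
\end{prop}
\begin{proof}
Write $\varphi=\chi+\varphi_2(\tau)z^2+\cdots$. Here $\chi=W(0,0)=\sum_xm(x)$ is constant. By Lemma \ref{lem_ZR}, $\varphi_2(-1/\tau)=\tau^2\varphi_2(\tau)+\pi id\chi\tau$. The Eisenstein series $E_2=1-24\e(\tau)-\cdots$ satisfies $E_2(-1/\tau)=\tau^2E_2(\tau)+6\tau/(\pi i)$. Hence $\varphi_2+\frac{\pi^2}6d\chi E_2$ is a holomorphic modular form of weight $2$ for $\mathrm{SL}_2(\Z)$, and so it is zero. Its constant term gives $\sum_xm(x)(x-\frac12)^2=d\chi/12$, which is the assertion.
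\end{proof}

\subsection{Sign rule}\label{sec_sign}
From here to the end of Section \ref{sec_proof} we assume $0<\ep\le\frac1{12}$.

\begin{lem}\label{lem_pos}
The following hold.
\begin{enumerate}
\item $m(x)=h_{x+\ep,x+\ep}$ for $x\notin\Z$. In particular $m(-\ep)=1$, and $M(u)\ge0$ for $u\ne0$.
\item $M(y)=m(y)+m(-y)\ge m(-y)$ for $0<y\le\ep$.
\item $M(\ep)\ge1$ and $\ep\in\Q$.
\end{enumerate}
\end{lem}
\begin{proof}
By Theorem \ref{thm_odd} (1), odd classes contribute only to $m(0)$ and $m(1)$. This gives (1). For (2), note that $M(y)=m(y)+m(1+y)$ and $m(1+y)=m(-y)$. Taking $y=\ep$ gives $M(\ep)\ge1$. By Proposition \ref{prop_nu}, $M$ is supported on $\Q/\Z$.
\end{proof}

For $a,l\ge1$, set
\[
S(a,l)=\sum_{k:\ l\mid k\mid a}\nu_k.
\]
By Proposition \ref{prop_nu}, this is the value of $S_a$ at any point of order $l$.

\begin{prop}\label{prop_sign}
Let $a\ge1$ and $u,v\in\Q/\Z$, with $\ord(u)=l$ and $\ord(v)=\ord(a\ep)$.
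\begin{enumerate}
\item If $\|u\|>\|v\|+\ep$, then $S(a,l)\ge0$.
\item If $\|u\|<\|v\|-\ep$, then $S(a,l)\le0$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $v=ja\ep$ in $\R/\Z$, with $j\ge1$ prime to $\ord(a\ep)$. By the Chinese remainder theorem we may take $j$ prime to every $k$ with $\nu_k\ne0$ as well. Then $S_{ja}=S_a$. So we may replace $a$ by $ja$ and assume $v=a\ep$.

In both cases $\|u\pm a\ep\|>\ep$. Consider a vector of $R_a$ which contributes to $S_a(u)$, and represent $u$ by the real number in \eqref{eq_labels}. Then $x=u+a\ep$ and $\bar x\equiv u-a\ep$ modulo $\Z$. Both lie in $[-\ep,1+\ep]$ and have distance more than $\ep$ from $\Z$, so both lie in $(0,1)$. Thus $\sin\pi(u+a\ep)>0$. By \eqref{eq_sigma}, $\sin\pi(u-a\ep)=\sigma\sin\pi\bar x$ has the sign $\sigma$. Hence $\sigma$ is the sign of
\[
2\sin\pi(u+a\ep)\sin\pi(u-a\ep)=\cos2\pi v-\cos2\pi u.
\]
This is positive in case (1) and negative in case (2).
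\end{proof}

\begin{lem}\label{lem_12}
We have $\nu_1\le-1$ and $0\le\nu_2\le-\nu_1$.
\end{lem}
\begin{proof}
The vectors of $R_1$ which contribute to $\nu_1=S_1(0)$ have integral charges, so $p\in\{0,-1\}$ and $q\in\{0,1\}$. If $(p,q)=(0,1)$, the vector is c-c primary. If $(p,q)=(-1,0)$, its image under $v\mapsto v^*$ is c-c primary of charge $(1,0)$. Both cases are excluded by Theorem \ref{thm_odd} (1). The other two charges have $\sigma=-1$, and the vacuum occurs. Hence $\nu_1\le-1$.

Proposition \ref{prop_sign} with $a=2$ and $v=2\ep$ gives $\nu_1+\nu_2\le0$ for $u=0$, and $\nu_2\ge0$ for $u=\frac12$.
\end{proof}

Define the set of \textbf{exceptional indices} by
\[
\mathcal E=\{k\ge3\mid\nu_k\ne0,\ 2k\ep\notin\Z\}.
\]
For $A\ge3$, let $\theta(A)$ be the maximum of $\|u\|$ over the elements $u$ of order $A$. It equals $\frac12-\frac1{2A}$ for $A$ odd, $\frac12-\frac1A$ for $4\mid A$, and $\frac12-\frac2A$ otherwise.

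\begin{lem}\label{lem_exc}
Let $k\in\mathcal E$ and $r=\ord(k\ep)$. Then $r\ge3$, $\ord(\ep)$ divides $kr$, and
\begin{equation}\label{eq_AB}
\theta(A)\le\frac1B+\ep
\end{equation}
holds for $(A,B)=(k,r)$ or for $(A,B)=(r,k)$.
\end{lem}
\begin{proof}
The first two assertions are clear. We have $S(k,k)=\nu_k\ne0$. By Proposition \ref{prop_sign}, $\theta(k)>\frac1r+\ep$ implies $\nu_k\ge0$, and $\theta(r)>\frac1k+\ep$ implies $\nu_k\le0$. So one of these two inequalities fails.
\end{proof}

\section{Central charges above three and singularity theory}

The sign rule leaves the indices $k$ with $2k\ep\in\Z$ unrestricted in size. In Section \ref{sec_ineq} we control their contribution by the sum rule. Section \ref{sec_proof} proves Theorem \ref{thm_main}, and Section \ref{sec_ex} discusses examples.

\subsection{An inequality from the sum rule}\label{sec_ineq}
Let $\bar B_2$ be the periodic extension of $B_2|_{[0,1]}$. It satisfies
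\begin{equation}\label{eq_dist}
\sum_{j=0}^{k-1}\bar B_2\Bigl(u+\frac jk\Bigr)=\frac1k\bar B_2(ku).
\end{equation}
For a finitely supported function $P$ on $\R/\Z$, set
\[
\Lambda(P)=\sum_uP(u)\bigl(\ep-6\bar B_2(u)\bigr)-12\sum_{\|u\|<\ep}\|u\|\,P(u).
\]
By \eqref{eq_dist},
\begin{equation}\label{eq_LU}
\Lambda(U_k)=k\ep-\frac1k\qquad\text{for }k\le1/\ep.
\end{equation}

\begin{lem}\label{lem_LM}
We have $\Lambda(M)\le24\ep$.
\end{lem}
\begin{proof}
The difference $B_2-\bar B_2$ vanishes on $[0,1]$, and it equals $2y$ at $-y$ and at $1+y$ for $0<y\le\ep$. By Proposition \ref{prop_sum} and Lemma \ref{lem_pos},
\[
\sum_uM(u)\bigl(\ep-6\bar B_2(u)\bigr)=24\sum_{0<y\le\ep}y\,m(-y)\le24\ep+24\sum_{0<y<\ep}y\,M(y).
\]
Since $M$ is even, this is the assertion.
\end{proof}

Let $n$ be the least positive integer with $2n\ep\in\Z$, and set $s=n\ep\in\frac12\Z_{>0}$. Then $n\ge6$, and $2k\ep\in\Z$ if and only if $n\mid k$. The function
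\[
M'=\sum_{n\mid k}\nu_kU_k
\]
is constant on each coset $C$ of $\frac1n\Z/\Z$ in $\Q/\Z$. We write $M'(C)$ for its value, $1_C$ for the characteristic function of $C$, and $C_\ep$ for the coset of $\ep$.

\begin{lem}\label{lem_coset}
Set $\beta=s(1-12\ep)-\frac{5\ep}{2s}$. Then $\beta\ge\frac12(1-22\ep)$. For every coset $C$,
\[
M'(C)\ge0,\qquad\Lambda(1_C)\ge\beta.
\]
Moreover $M'(C_\ep)\ge1$ and $\Lambda(1_{C_\ep})\ge\beta+12\ep$.
\end{lem}
\begin{proof}
The expression $\beta$ increases with $s$, and $s\ge\frac12$. This gives the first bound.

Every coset $C$ contains an element $u$ whose order is divisible by $n$, as one checks in each primary component of $\Q/\Z$. For $C=C_\ep$ we may take $u=\ep$. Then $U_k(u)=0$ unless $n\mid k$, so $M'(C)=M(u)$. The bounds on $M'$ now follow from Lemma \ref{lem_pos}.

Since $\Lambda(1_C)=\Lambda(1_{-C})$, we may assume that $C$ is the image of $\frac1n(\gamma+\Z)$ with $0\le\gamma\le\frac12$. By \eqref{eq_dist} and $\frac1n=\frac\ep s$,
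\[
\Lambda(1_C)=s-\frac\ep s\bigl(6B_2(\gamma)+12T\bigr),\qquad T=\sum_{y\in\gamma+\Z,\ |y|<s}|y|.
\]
Summing the arithmetic progressions gives
\[
\begin{array}{l|l|l}
&T&6B_2(\gamma)+12T\\ \hline
s\in\Z,\ \gamma=0&s^2-s&12s^2-12s+1\\
s\in\Z,\ \gamma>0&s^2&\le12s^2+1\\
s\notin\Z,\ \gamma<\frac12&s^2-\frac14+\gamma&12s^2+6\gamma^2+6\gamma-2\\
s\notin\Z,\ \gamma=\frac12&(s-\frac12)^2&12s^2-12s+\frac52
\end{array}
\]
The last column is always at most $12s^2+\frac52$. The coset $C_\ep$ belongs to the first or the last row, where it is at most $12s^2-12s+\frac52$. The bounds on $\Lambda$ follow.
\end{proof}

Lemma \ref{lem_LM} and \eqref{eq_LU} give
\begin{equation}\label{eq_master}
24\ep\ \ge\ \nu_1(\ep-1)+\nu_2\bigl(2\ep-\tfrac12\bigr)+\sum_{k\in\mathcal E}\nu_k\Lambda(U_k)+\sum_CM'(C)\Lambda(1_C).
\end{equation}
By Lemma \ref{lem_12},
\begin{equation}\label{eq_first}
\nu_1(\ep-1)+\nu_2\bigl(2\ep-\tfrac12\bigr)\ge-\nu_1\bigl(\tfrac12+\ep\bigr)\ge\tfrac12+\ep.
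\end{equation}

\begin{prop}\label{prop_22}
If $\ep<\frac1{22}$, then there is $k\in\mathcal E$ with $\Lambda(U_k)\ne0$.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{lem_coset} we have $\beta>0$, and the last sum in \eqref{eq_master} is at least $\beta+12\ep\ge\frac12+\ep$. With \eqref{eq_first} this gives $24\ep\ge1+2\ep$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{thm_main} (1)]
Since $c=3+6\ep$, the assumption is $0<\ep<\frac1{22}$. By Proposition \ref{prop_22}, $\mathcal E$ is not empty. Take $k\in\mathcal E$ and let $(A,B)$ be as in Lemma \ref{lem_exc}. Then $\theta(A)<\frac13+\frac1{22}<\frac7{18}$. This leaves six values of $A$, and \eqref{eq_AB} bounds $B$ as follows:
\[
\begin{array}{c|cccccc}
A&6&4&10&3&14&8\\ \hline
\theta(A)&\frac16&\frac14&\frac3{10}&\frac13&\frac5{14}&\frac38\\
B&3,\dots,8&3,4&3&3&3&3
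\end{array}
\]
The order of $\ep$ divides $AB$ and exceeds $22$, so it is one of $24,30,36,42,48$. These numbers are even, and $\ep\cdot\ord(\ep)<\frac{48}{22}<3$. Hence $\ep=1/\ord(\ep)$.

If $\ep=\frac1{48}$, then $(A,B)=(6,8)$, which violates \eqref{eq_AB}. If $\ep=\frac1{36}$, then $(A,B)=(6,6)$ for every $k\in\mathcal E$, so $\mathcal E=\{6\}$. But then $\Lambda(U_6)=0$ by \eqref{eq_LU}, contrary to Proposition \ref{prop_22}. Therefore $\ep\in\{\frac1{42},\frac1{30},\frac1{24}\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} (2)]
Here $\ep=\frac1{42}$, $n=21$ and $s=\frac12$. By the table above, $(A,B)$ is $(6,7)$ or $(14,3)$, so $\mathcal E\subset\{3,6,7,14\}$.

Apply Proposition \ref{prop_sign} with $a=6$. The choices $u=\frac13$ and $v=\frac17,\frac37$ give $\nu_3+\nu_6=0$, and $u=\frac12$, $v=\frac17$ gives $\nu_2+\nu_6\ge0$. Apply it with $a=14$ and $v=\frac13$. The choices $u=\frac17,\frac37$ give $\nu_7+\nu_{14}=0$, and $u=\frac12$ gives $\nu_2+\nu_{14}\ge0$. Thus
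\[
\nu_6=-\nu_3,\qquad\nu_{14}=-\nu_7,\qquad\nu_3\le\nu_2,\qquad\nu_7\le\nu_2.
\]
By \eqref{eq_LU}, the values of $42\Lambda(U_k)$ for $k=1,2,3,6,7,14$ are $-41,-19,-11,-1,1,11$. Multiplying \eqref{eq_master} by $42$ and using Lemma \ref{lem_coset}, we obtain
\begin{align*}
24\ \ge\ {}&-2\nu_1+22M'(C_\ep)+39(-\nu_1-\nu_2)\\
&+10(\nu_2-\nu_3)+10(\nu_2-\nu_7)+10\sum_{C\ne C_\ep}M'(C).
\end{align*}
The first two terms are at least $2$ and $22$, and the others are non-negative. Hence $\nu_1=-1$, $\nu_2=\nu_3=\nu_7=1$ and $M'=1_{C_\ep}=U_{42}-U_{21}$. So
\[
M=U_{42}-U_{21}-U_{14}+U_7-U_6+U_3+U_2-U_1
\]
is the characteristic function of the elements of order $42$.

We now use Lemma \ref{lem_pos} and the symmetry $m(x)=m(1-x)$. From $M(\ep)=1=m(-\ep)$ we get $h_{2\ep,2\ep}=m(\ep)=0$. Thus $h_{\ep,\ep}=0$ by Theorem \ref{thm_odd} (2). From $0=M(0)=2m(0)=2(h_{\ep,\ep}-h_{\ep,1+\ep})$ we get $h_{\ep,1+\ep}=0$. By Lemma \ref{lem_ZR}, $h_{1+\ep,\ep}=h_{1+\ep,1+\ep}=0$ as well. In particular there are no odd classes.

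We have $m(x)=M(x)$ for $\ep<x<1-\ep$. Outside this interval, $m$ is non-zero only at $-\ep$ and $1+\ep$, where it equals $1$. Hence $h_{p,p}=1$ for
\[
42p\in\{0,6,12,14,18,20,24,26,30,32,38,44\},
\]
and $h_{p,p}=0$ otherwise. These are the numbers $14i+6j$ with $0\le i\le1$ and $0\le j\le5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main} (3)]
Rationality is Lemma \ref{lem_pos} (3). Let $\ep\le\ep_0<\frac1{12}$. It suffices to bound $\ord(\ep)$ in terms of $\ep_0$.

Suppose $\mathcal E\ne\emptyset$, and let $(A,B)$ be as in Lemma \ref{lem_exc}. Then $\frac12-\frac2A\le\theta(A)<\frac5{12}$, so $A<24$. Also $\frac16\le\theta(A)<\frac1B+\frac1{12}$, so $B<12$. Hence $\ord(\ep)<288$.

Suppose $\mathcal E=\emptyset$. If $s\ge3/(1-12\ep_0)$, then $\beta>2\ge24\ep$, which contradicts \eqref{eq_master}, \eqref{eq_first} and Lemma \ref{lem_coset}. So $s<3/(1-12\ep_0)$. Since $\ep\ge\frac1{42}$ by (1), we have $\ord(\ep)\le2n=2s/\ep\le84s$.
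\end{proof}

\subsection{Minimal models and exceptional singularities}\label{sec_ex}
The Landau--Ginzburg model of a quasi-homogeneous singularity with weights $w_i$ has central charge $3\sum_i(1-2w_i)$ \cite{VW}. The exceptional unimodal singularities \cite{Ar} of smallest central charge are the following.
\[
\begin{array}{c|c|l}
\ep&c&\text{singularity}\\ \hline
1/42&22/7&E_{12}:\ x^3+y^7\\
1/30&16/5&E_{13}:\ x^3+xy^5,\qquad Z_{11}:\ x^3y+y^5\\
1/24&13/4&E_{14}:\ x^3+y^8,\qquad Q_{10}:\ x^2z+y^3+z^4\\
1/22&36/11&Z_{12}:\ x^3y+xy^4
\end{array}
\]
So the three values in Theorem \ref{thm_main} (1), and the end point of the interval, all belong to this list. The series in Theorem \ref{thm_main} (2) is the Poincar\'e series of the Jacobi ring $\C[x,y]/(x^2,y^6)$ of $E_{12}$.

Let $\mathcal M_k$ be the diagonal $N=2$ minimal model of central charge $\frac{3k}{k+2}$. We quote the existence of these theories from the literature \cite{Ge,Gray}; it is not used in any proof above. The products $\mathcal M_1\otimes\mathcal M_5$ and $\mathcal M_1\otimes\mathcal M_6$ have central charges $\frac{22}7$ and $\frac{13}4$. Thus the gap $(3,\frac{22}7)$ cannot be enlarged. The products $\mathcal M_1\otimes\mathcal M_k$ also show that $4$ is an accumulation point, so Theorem \ref{thm_main} (3) cannot hold with $c_0=4$.

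\begin{rem}
Modular invariance cannot be omitted. For every real $c\ge3$ the simple $N=2$ vacuum module is unitary \cite{BFK}, and its tensor product with its anti-holomorphic copy is a unitary $N=(2,2)$ full VOA of central charge $(c,c)$.
\end{rem}

\begin{rem}
We do not construct a full VOA with $c=\frac{16}5$; its existence is a prediction of the Landau--Ginzburg description. At $c=\frac{22}7$ we determine the Hodge numbers, but not the full VOA itself. Finally, the condition $p-q\in\Z$ in (F1) is used throughout, and theories that violate it are not treated here.
\end{rem}

\end{document}
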